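# Bounded Sobolev Norms for Linear Schrödinger Equations Under Arbitrary Resonant Perturbations

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction and statement of the theorems
2. Computation of approximate and exact eigenfunctions
3. Pure point spectrum and ellipticity of the monodromy operator
4. Reduction to the resonant parabola
5. Proof of the theorems

## 1. Introduction and statement of the theorems

This paper concerns the equation
$$i\partial_tu=-\Delta u+V(x,t)u,\qquad x\in\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d,\tag{1.1}$$
where $V$ is real and has period $T=2\pi/\omega$ in $t$. The eigenvalues of $-\Delta$ are integers, so we call the frequency $\omega>0$ *resonant* if it is rational. The flow conserves the $L^2$ norm. The question is whether, for $s>0$,
$$\|u(t)\|_{H^s}\le C_s\|u(0)\|_{H^s}\quad\text{for all }t.\tag{1.2}$$

Wang [W1] proved (1.2) for $d=1$ and $V=2\delta\cos x\cos t$ with $\delta$ small. That argument is indicated to extend to other analytic potentials, but it rests on spectral hypotheses which are verified only for small $\delta$. We prove (1.2) on the circle for *every* smooth potential and *every* resonant frequency, with no smallness or spectral hypothesis. We also show that this is the exact range of validity: (1.2) holds for all smooth $V$ if and only if $d=1$ and $\omega$ is rational.

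For general potentials the known estimates allow growth. Bourgain obtained the bound $t^\epsilon$ for smooth $V$ [B2]; see also [D, MR]. Logarithmic bounds hold for analytic and Gevrey $V$ [B1, W2, FZ], and intermediate classes are treated in [WX]. KAM methods give uniform bounds for small potentials and suitable non-resonant frequencies [EK, DSSV].

In the other direction, particular potentials on tori with unbounded solutions were constructed in [B1, C]. Generic instability is known for pseudodifferential perturbations of the harmonic oscillator [M].

*The Floquet Hamiltonian*

Let $S(t,\tau)$ be the propagator of (1.1), $S(t)=S(t,0)$, and let $U=S(T)$ be the monodromy operator. The Floquet Hamiltonian is
$$H=H_V=-i\partial_t-\Delta+V\quad\text{on }L^2(\mathbb T^d\times\mathbb R/T\mathbb Z).$$
In the basis $e^{i(k\cdot x+n\omega t)}$ it becomes $\operatorname{diag}(n\omega+|k|^2)+\hat V*$. Its eigenfunctions $H\phi=E\phi$ correspond to solutions $e^{-iEt}\phi$ of (1.1), and hence to eigenfunctions of $U$.

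**Theorem 1.** *Let $d=1$ and $\omega\in\mathbb Q$. Let $V$ be real analytic and not a function of $t$ alone. There are $C,c>0$ such that every normalized eigenfunction $\phi$ of $H$, with eigenvalue $E$, satisfies*
$$|\hat\phi(y)|\le C\sum_{i=1}^2e^{-c|y-y_i|},\qquad y\in\mathbb Z^2,\tag{1.3}$$
*for some $y_i=(j_i,(E-j_i^2)/\omega)$ with $j_i\in\mathbb Z$ and $|j_1+j_2|\le C$. If $V$ is even in $x$, one can take $j_2=-j_1$.*

**Theorem 2.** *Let $d=1$ and $\omega\in\mathbb Q$. Let $V$ be smooth, or more generally let $V\in W^{2,1}_{\rm loc}(\mathbb R;H^m(\mathbb T))$ for all $m$. Then $U$ has an orthonormal basis of smooth eigenfunctions, and for every $s\in\mathbb R$,*
$$C_s^{-1}\|u(0)\|_{H^s}\le\|u(t)\|_{H^s}\le C_s\|u(0)\|_{H^s}\quad\text{for all }t.$$

These contain Theorems 1 and 2 of [W1]. The next three theorems show that the assumptions on the frequency, the dimension and the time regularity are needed. Let $C^\infty$ be the Fréchet space of real smooth potentials of period $T$. For $\alpha>0$, let $\mathcal A_\alpha$ be the Banach algebra of those with $\sum|\hat V(k,n)|e^{\alpha(|k|+|n|)}<\infty$.

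**Theorem 3.** *Let $d=1$, let $\omega$ be any irrational number, and let $X=C^\infty$ or $X=\mathcal A_\alpha$. For $V$ in a residual subset of $X$, the operator $H_V$ has no eigenvalue, and every nonzero solution satisfies $\sup_{t>0}\|u(t)\|_{H^s}=\infty$ for every $s>0$.*

**Theorem 4.** *Let $d\ge2$ and $\omega\in\mathbb Q$. For $V$ in a residual subset of $C^\infty$, there is a smooth solution with $\sup_{t>0}\|u(t)\|_{H^s}=\infty$ for every $s>0$.*

**Theorem 5.** *Let $d=1$ and $V=\delta|\sin(t/2)|\cos x$ with $\delta>0$, so that $\partial_t^2V$ is a measure but not a function. For each $s>0$, (1.2) holds if and only if $\delta>2/\pi$.*

**Corollary.** *Fix $d$, $\omega$ and $s>0$. Then (1.2) holds for every $V\in C^\infty$ if and only if $d=1$ and $\omega\in\mathbb Q$.*

Indeed, for $d\ge2$ and irrational $\omega$, apply Theorem 3 to functions of $(x_1,t)$. The same classification therefore holds for analytic potentials, except possibly when $d\ge2$ and $\omega\in\mathbb Q$. We do not settle that case.

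At resonance $U$ is, up to a phase, a compact perturbation of the identity, which gives pure point spectrum [EV]; see [T] for general periods. The new observation is that this perturbation is *elliptic* of order $-2$. Its leading coefficient is a variance of $V$ and so cannot vanish. Its inverse powers then supply conserved Sobolev norms.

Several ingredients have earlier sources. For Wang's potential, the $j^{-2}$ law for local eigenvalues is Lemma 4.1 of [W1], and sect. 4 follows the Feshbach approach of that paper. Lemma 2.1 is a WKB expansion of the kind used in KP theory [K], and Lemma 2.2 uses the Madelung variables. Theorem 3 is modelled on the generic absence of eigenvalues under rank one perturbations [G, DMS].

*Notation.* All measures on tori are normalized, and $(\cdot,\cdot)$ is the $L^2$ product. We write $[f](t)$ for the mean of $f$ in $x$, and $\langle f\rangle$ for its mean in $(x,t)$. Replacing $V$ by $V-[V]$ multiplies all solutions by $\exp(i\int_0^t[V])$, so it does not change Sobolev norms.

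## 2. Computation of approximate and exact eigenfunctions

For $\xi\in\mathbb Z^d$ put $\partial=\xi\cdot\nabla$. As differential expressions,
$$H\big(e^{i(\xi\cdot x-|\xi|^2t)}a\big)=e^{i(\xi\cdot x-|\xi|^2t)}(H-2i\partial)a.\tag{2.1}$$
Inverses of derivatives are taken on functions with zero mean in $x$.

**Lemma 2.1.** *Let $V\in C^\infty$, $[V]=0$, $M\ge3$, and let $N$ be large. Assume one of the following:*

- *$d=1$ and $|\xi|=N$;*
- *the $x$-frequencies of $V$ lie in $|k|\le K$, and $|k\cdot\xi|\ge N$ for $0<|k|\le MK$.*

*Then there are a periodic function $a$ with $\langle a\rangle=1$ and a real number $\mu$ such that, in every $C^r$ norm,*
$$a=1+O(N^{-1}),\qquad (H-2i\partial-\mu)a=O(N^{-M}),$$
*and*
$$\mu=\frac14\sum_{k\ne0,\,n}\frac{|k|^2|\hat V(k,n)|^2}{(k\cdot\xi)^2}+O(N^{-3}).\tag{2.2}$$
*The estimates are uniform for $V$ in bounded sets, and $\mu$ is continuous in $V$. For $d=1$, $\mu$ is a fixed polynomial in $1/\xi$.*

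*Proof.* Put $a_0=1$ and solve successively
$$2i\partial a_{m+1}=Ha_m-\sum_{r=1}^m\mu_ra_{m-r}.\tag{2.3}$$
This determines $a_{m+1}-[a_{m+1}]$, provided the right side has zero mean in $x$, that is,
$$i[a_m]'=[Va_m]-\sum_{r=1}^m\mu_r[a_{m-r}].\tag{2.4}$$
Since $[V]=0$, the function $[Va_m]$ does not depend on $[a_m]$. For $m\ge1$ we take $\mu_m=\langle Va_m\rangle$. Then (2.4) has a unique periodic solution with $\langle a_m\rangle=0$.

Each $\partial^{-1}$ gains a factor $N^{-1}$, so $a_m,\mu_m=O(N^{-m})$. The sums $a=\sum_{m\le M}a_m$ and $\mu=\sum_{m\le M}\mu_m$ give an error $O(N^{-M})$. As $H-2i\partial$ is symmetric, $\operatorname{Im}\mu=O(N^{-M})$, and we replace $\mu$ by its real part.

Let $G=\partial^{-1}V$. Since $[VG]=[G\partial G]=0$, we have $\mu_1=0$, $a_1=G/2i$ and $\partial a_2=-\frac14HG$. Therefore
$$\mu_2=-\langle G\,\partial a_2\rangle=\tfrac14\langle G(-iG_t-\Delta G+G\partial G)\rangle=\tfrac14\langle|\nabla G|^2\rangle,\tag{2.5}$$
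which gives (2.2). ∎

For Theorem 3 we need exact eigenfunctions. We obtain them by changing the potential slightly.

**Lemma 2.2.** *Let $d=1$, $\alpha>0$, and let $V$ be a real trigonometric polynomial. For large $N\in\mathbb N$ there is $V^N\in\mathcal A_\alpha$ with $\|V^N-V\|_{\mathcal A_\alpha}=O(1/N)$ and the following property. For each $n\in\mathbb Z$, $H_{V^N}$ has the eigenvalue $N^2+n\omega+\langle V\rangle$, with an eigenfunction*
$$g=e^{i(Nx+\beta(t))}\big(1+O(1/N)\big),\qquad\beta\text{ real}.$$
*On bounded sets of polynomials of fixed degree, the estimates are uniform and $V^N$ is continuous in $V$.*

*Proof.* Assume first that $[V]=0$. For $\rho>0$ and real $\Theta$, the function $\sqrt\rho\,e^{i\Theta}$ solves (1.1) with the real potential
$$V^N=-\Theta_t-\Theta_x^2+(\sqrt\rho)_{xx}/\sqrt\rho,$$
provided that $\rho_t+2(\rho\Theta_x)_x=0$. Put
$$\rho=1+\frac V{2N^2},\qquad v=\frac1\rho\Big(J(t)-\frac{\partial_x^{-1}V_t}{4N^2}\Big),$$
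with $J$ chosen so that $[v]=N$. Then $\rho_t+2(\rho v)_x=0$ exactly.

In the algebra $\mathcal A_{2\alpha}$ we have $[1/\rho]=1+O(N^{-4})$. Hence $J=N+O(N^{-2})$ and $v=N-V/2N+O(N^{-2})$. Take
$$\Theta=Nx-N^2t+\partial_x^{-1}(v-N).$$
Derivatives are bounded from $\mathcal A_{2\alpha}$ to $\mathcal A_\alpha$, so $V^N=V+O(1/N)$ in $\mathcal A_\alpha$. The required eigenfunction is $e^{i(N^2+n\omega)t}\sqrt\rho\,e^{i\Theta}$.

In general, apply this to $V-[V]$, add $[V]$ to the potential, and multiply $g$ by $\exp(-i\int_0^t([V]-\langle V\rangle))$. ∎

**Lemma 2.3.** *Let $d=1$ and $V\in C^\infty$. If (1.1) has a solution $u\in C(\mathbb R;L^2)$ with $|u|\equiv1$, then $V$ does not depend on $x$.*

*Proof.* Put $c_j(t)=e^{ij^2t}\hat u(j,t)$, so that $\|c'\|_{\ell^2}\le\|V\|_\infty$. For $k\neq0$ let $b^k_j=c_{j+k}\bar c_j$. The $k$-th Fourier coefficient of $|u|^2$ vanishes, so $\sum_jb^k_j(t)e^{-2ijkt}=0$. Hence, for $t\in I=[t_0,t_0+\pi/|k|]$,
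$$\sum_jb_j^k(t_0)e^{-2ijkt}=-\int_{t_0}^t\sum_j(b^k_j)'(\tau)e^{-2ijkt}\,d\tau.$$
These exponentials are orthogonal on $I$. By Cauchy–Schwarz and Parseval,
$$\sum_j|b^k_j(t_0)|^2\le|I|\int_I\sum_j|(b^k_j)'|^2\,d\tau.$$
Integrate over $t_0\in[0,1]$, multiply by $k^2$ and sum over $k$:
$$\int_0^1\sum_{j,l}(j-l)^2|c_j|^2|c_l|^2\,dt\le4\pi^2(1+\pi)\|V\|_\infty^2.$$
Thus $u(t)\in H^1$ for some $t$, and so $u\in C(\mathbb R;H^1)$.

The continuity equation now gives $\partial_x\operatorname{Im}(\bar uu_x)=0$. Hence $u=\gamma(t)e^{ijx}$ for a fixed $j$, and $V=(iu_t+u_{xx})/u$ is independent of $x$. ∎

## 3. Pure point spectrum and ellipticity of the monodromy operator

Let $V$ be as in Theorem 2, with $[V]=0$ and $V\ne0$. Replacing $T$ by a multiple, we assume $T\in2\pi\mathbb N$. Put
$$\kappa=\tfrac14\langle V^2\rangle>0.$$
Let $D=-i\partial_x$, so that $e^{-iTD^2}=I$, and let $D^{-1}$ vanish on constants. We write $O(D^{-m})$ for operators bounded from $H^s$ to $H^{s+m}$ for every $s$, uniformly for times in $[0,T]$. By the Dyson series, $S(t,\tau)=O(D^0)$.

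**Lemma 3.1.** *For every $s$, the operator $I-U-iT\kappa D^{-2}$ is compact from $H^s$ to $H^{s+2}$.*

*Proof.* Let $G=\partial_x^{-1}V$, $b=-\frac14\partial_x^{-1}HG$ and $r=Hb$. The function $b$ is periodic and absolutely continuous in $t$, and $r\in L^1([0,T];H^m)$ for all $m$. The computation (2.5) gives $\langle r\rangle=\langle Vb\rangle=\kappa$. Define
$$\Phi(t)=I+\frac{G}{2i}D^{-1}+bD^{-2},\qquad Y(t)=\Phi(t)e^{-itD^2}.$$
Applying (2.1) to each $e^{ijx}$ gives $HY=Be^{-itD^2}$. Here $B=rD^{-2}+V\Pi_0$, and $\Pi_0$ is the projection on constants. By Duhamel's formula,
$$Y(T)=S(T,\tau)Y(\tau)+i\int_\tau^TS(T,t)B(t)e^{-itD^2}dt.\tag{3.1}$$
The integral is $O(D^{-2})$, and $\Phi=I+O(D^{-1})$. Hence
$$S(T,\tau)=e^{i\tau D^2}+O(D^{-1}).\tag{3.2}$$

Now take $\tau=0$. Since $Y(T)=Y(0)=\Phi(0)$, (3.1) gives $(I-U)\Phi(0)=O(D^{-2})$. By (3.2), $I-U=O(D^{-1})$, so in fact $I-U=O(D^{-2})$. It follows that $(I-U)\Phi(0)=I-U+O(D^{-3})$. Inserting (3.2) in (3.1), we obtain
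$$I-U=i\Big(\int_0^Te^{itD^2}r(t)e^{-itD^2}dt\Big)D^{-2}+O(D^{-3}).$$

Expand $r=\sum_kr_k(t)e^{ikx}$. The corresponding series for the integral converges in operator norm on every $H^s$. The term $k=0$ is $T\kappa I$. A term with $k\ne0$ is a weighted shift with weights
$$\int_0^Tr_k(t)e^{it(2jk+k^2)}dt.$$
These tend to $0$ as $|j|\to\infty$ by the Riemann–Lebesgue lemma, so each such term is compact. ∎

**Lemma 3.2.** *Let $U$ be unitary on $L^2(\mathbb T)$. Assume that $I-U:H^s\to H^{s+2}$ is Fredholm of index $0$ for every $s$. Then $U$ has an orthonormal basis of smooth eigenfunctions, and $\sup_{n\in\mathbb Z}\|U^n\|_{H^s\to H^s}<\infty$ for every $s$.*

*Proof.* The dimension of the kernel of $I-U$ on $H^s$ is nonincreasing in $s$. The codimension of the range is the dimension of the kernel of the adjoint on $H^{-s-2}$, and is nondecreasing in $s$. The two are equal, so both are constant. Thus the kernel is a finite dimensional subspace of $C^\infty(\mathbb T)$.

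Let $\Pi$ be the orthogonal projection on this kernel, and put $A=I-U+\Pi$. Since $U$ is unitary, $A$ is normal, is injective on $L^2$, and commutes with $U$. It has index $0$, so it is an isomorphism $H^s\to H^{s+2}$ for $s\ge0$. For $m\in\mathbb N$ we get, uniformly in $n$,
$$\|U^nu\|_{H^{2m}}\asymp\|A^{-m}U^nu\|_{L^2}=\|A^{-m}u\|_{L^2}\asymp\|u\|_{H^{2m}}.$$
Interpolation and duality give the bound for all $s$.

Finally, $I-U$ is compact and normal, so it has an orthonormal eigenbasis. Each eigenfunction lies in the range of every $A^m$, and is therefore smooth. ∎

## 4. Reduction to the resonant parabola

In this section $d=1$, $V\neq0$ is analytic, $[V]=0$, $1/\omega\in\mathbb N$ and $|E|\le\omega/2$. We regard $H$ as a matrix indexed by $y=(k,n)\in\mathbb Z^2$, and subscripts denote restrictions.

Let $\lambda(y)=n\omega+k^2\in\omega\mathbb Z$. Its zeros are the points $p_l=(l,-l^2/\omega)$, $l\in\mathbb Z$. Put
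$$\Sigma=[-L,L]^2\cup\{p_l:l\in\mathbb Z\},\qquad\Omega=\mathbb Z^2\setminus\Sigma.$$
Fix $c>0$ with $\sum|\hat V(z)|e^{2c|z|}<\infty$. On matrices we use the submultiplicative norm
$$\|K\|_*=\sum_ze^{2c|z|}\sup_y|K(y+z,y)|.$$

**Lemma 4.1.** *For $L$ large, $\Gamma_E=(H_\Omega-E)^{-1}$ exists and $\|\Gamma_E\|_*\le C$, uniformly in $|E|\le\omega/2$.*

*Proof.* On $\Omega$ we have $|\lambda-E|\ge\omega/2$. Let $K=|\lambda-E|^{-1/2}\hat V_\Omega|\lambda-E|^{-1/2}$. Then $\|K\|_*\le\sum_z|\hat V(z)|e^{2c|z|}w_L(z)$, where
$$w_L(z)=\sup_{|E|\le\omega/2}\ \sup_{y,\,y+z\in\Omega}|(\lambda(y)-E)(\lambda(y+z)-E)|^{-1/2}\le2/\omega.$$
Only $z=(k',n')$ with $k'\ne0$ occur, because $[V]=0$. For such $z$,
$$\lambda(y+z)-\lambda(y)=2kk'+k'^2+n'\omega.$$
So any bound on both $\lambda(y)$ and $\lambda(y+z)$ confines $y$ to a finite set. Hence $w_L(z)\to0$ as $L\to\infty$. By dominated convergence, $\|K\|_*\le1/2$ for large $L$, and a Neumann series finishes the proof. ∎

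Fix such an $L$, and define the Feshbach matrix
$$F_E=H_\Sigma-E-\hat V_{\Sigma\Omega}\Gamma_E\hat V_{\Omega\Sigma},\qquad\|F_E\|_*\le C.$$
If $(H-E)g=h$, then
$$g_\Omega=\Gamma_E(h_\Omega-\hat V_{\Omega\Sigma}g_\Sigma),\qquad F_Eg_\Sigma=h_\Sigma-\hat V_{\Sigma\Omega}\Gamma_Eh_\Omega.\tag{4.1}$$
For large $|l|$, every other point of $\Sigma$ is at distance at least $|l|$ from $p_l$. Let $\mu(l)=\kappa l^{-2}+O(|l|^{-3})$ be the polynomial in $1/l$ given by Lemma 2.1 with $M=4$.

**Lemma 4.2.** *For large $|l|$ and all $|E|\le\omega/2$,*
$$|F_E(p_l,p_l)|\ge|E-\mu(l)|-Cl^{-4}.$$

*Proof.* Let $g$ be the sequence of Fourier coefficients of $e^{i(lx-l^2t)}a$, with $a$ from Lemma 2.1. Then $g(p_l)=1$ and $\|(H-\mu(l))g\|=O(l^{-4})$. By (4.1) and the off-diagonal decay of $F$, we get $F_{\mu(l)}(p_l,p_l)=O(l^{-4})$. The lemma follows because
$$\partial_EF_E=-I-\hat V_{\Sigma\Omega}\Gamma_E^2\hat V_{\Omega\Sigma}\le-I.\qquad∎$$

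## 5. Proof of the theorems

*Proof of Theorem 1.* We first reduce to the setting of sect. 4. Passing to a multiple of the period gives $1/\omega\in\mathbb N$. Removing $[V]$ shifts $E$ by $\langle V\rangle$ and convolves $\hat\phi$ with an exponentially decaying sequence. Translating in $n$ gives $|E|\le\omega/2$. These operations only change the constants in (1.3).

Fix $L_1$ large, independently of $E$. Call $l$ *resonant* if
$$|l|>L_1\quad\text{and}\quad|E-\mu(l)|\le\tfrac\kappa4|l|^{-3}.$$
Since $\mu'(l)=-2\kappa l^{-3}(1+o(1))$, there is at most one resonant $l$ of each sign. If $l$ is resonant, then $E>0$ and $\big||l|-\sqrt{\kappa/E}\big|\le C$. If $V$ is even, then $\mu(l)=\mu(-l)$.

Let $\mathcal R=\{p_l:l\text{ resonant}\}$, and let $Q=[-L,L]^2\cup\{p_l:|l|\le L_1\}$. The sequence $f=\hat\phi_\Sigma$ satisfies $F_Ef=0$. For $y=p_l\notin Q\cup\mathcal R$, Lemma 4.2 gives
$$|f(y)|\le C|l|^3\sum_{y'\in\Sigma\setminus\{y\}}e^{-2c|y-y'|}|f(y')|\le\tfrac12\sup_{y'\in\Sigma}e^{-c|y-y'|}|f(y')|.$$
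The last step uses $|y-y'|\ge|l|>L_1$. Since $f$ is bounded, iteration yields
$$|f(y)|\le\max_{y'\in Q\cup\mathcal R}e^{-c|y-y'|}|f(y')|\quad\text{on }\Sigma.$$
Put $m=\max_Q|f|$. By (4.1),
$$|\hat\phi(y)|\le Cme^{-c|y|}+C\sum_{y'\in\mathcal R}e^{-c|y-y'|},\qquad y\in\mathbb Z^2.\tag{5.1}$$
If $\mathcal R$ is empty, this is (1.3) with $j_1=j_2=0$.

Otherwise let $R=\min_{y'\in\mathcal R}|y'|$. We claim that $m\le Ce^{-cR/4}$. If not, there is a sequence of eigenfunctions $\phi_\nu$ with $m_\nu e^{cR_\nu/4}\to\infty$. Then $R_\nu\to\infty$ and $0\neq E_\nu\to0$. By (5.1),
$$|\hat\phi_\nu(y)|/m_\nu\le Ce^{-c|y|}\quad\text{for }|y|\le R_\nu/3.$$
Along a subsequence, these truncated sequences converge in $\ell^2$ to some $\psi$ with $\max_Q|\psi|=1$ and $|\psi(y)|\le Ce^{-c|y|}$.

Since $m_\nu^{-1}\le e^{cR_\nu/4}$, the region $|y|>R_\nu/3$ contributes $o(1)$ to the equation for $\hat\phi_\nu/m_\nu$ at any fixed site. It also contributes $o(1)$ to the product $(\hat\phi_\nu/m_\nu,\psi)$. The first fact gives $H\psi=0$, so $\psi$ is orthogonal to every $\hat\phi_\nu$. The second then gives
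$$0=(\hat\phi_\nu/m_\nu,\psi)\to\|\psi\|^2,$$
a contradiction.

The claim shows that $me^{-c|y|}\le Ce^{-c|y-y'|/4}$ for the point $y'\in\mathcal R$ with $|y'|=R$. So (5.1) implies (1.3). If there is only one resonant index $j_1$, we take $j_2=-j_1$. ∎

*Proof of Theorem 2.* We may assume $[V]=0$, and the case $V=0$ is trivial. By Lemma 3.1 and $\kappa>0$, Lemma 3.2 applies to the monodromy operator over a period $T\in2\pi\mathbb N$. Writing $S(t)=S(t-nT)U^n$ gives the upper bound. The lower bound follows by duality, since $S(t)^{-1}=S(t)^*$.

The monodromy operator over the original period preserves the eigenspaces of this $U$. They are finite dimensional and consist of smooth functions, so it too has a smooth eigenbasis. ∎

*Proof of Theorem 3.* Let $\phi_0\in L^2(\mathbb T\times\mathbb R/T\mathbb Z)$ be a unit vector whose modulus is not constant. Choose a real trigonometric polynomial $W_1$ with
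$$\langle W_1\rangle=0,\qquad\|W_1\|_\infty\le1,\qquad\gamma=(W_1\phi_0,\phi_0)>0.$$
Put $\epsilon=\epsilon(\phi_0)=\frac1{100}\min(\gamma,\|\phi_0\|_{L^1})$. Let $\mathcal F=\mathcal F(\phi_0)$ be the set of $V\in X$ for which $H_V$ has an eigenfunction $\phi$, not necessarily normalized, with $\|\phi-\phi_0\|\le\epsilon$.

Let $V,V+W\in\mathcal F$, with such eigenpairs $(\phi,E)$ and $(\phi',E')$. Then $(E'-E)(\phi',\phi)=(W\phi',\phi)$, so
$$|E'-E-(W\phi_0,\phi_0)|\le5\epsilon\|W\|_\infty.\tag{5.2}$$
Thus $E=E(V)$ is a well defined Lipschitz function on $\mathcal F$. By weak compactness of the ball $\|\phi-\phi_0\|\le\epsilon$, the set $\mathcal F$ is closed.

We show that $\mathcal F$ has empty interior. Otherwise its interior contains a segment $V_\theta=V_0+\theta W_1$, $0\le\theta\le\theta_1$, with $V_0$ a trigonometric polynomial. By (5.2), $E(V_{\theta_1})>E(V_0)$.

By Weyl's theorem, $N^2/\omega$ is equidistributed modulo $1$. So there are $N\to\infty$ and $n=n(N)$ such that
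$$E_N=N^2+n\omega+\langle V_0\rangle$$
tends to the midpoint of $(E(V_0),E(V_{\theta_1}))$. The potentials $V_\theta^N$ of Lemma 2.2 tend to $V_\theta$ in $X$, uniformly in $\theta$. By the intermediate value theorem, for large $N$ there is a $\theta$ such that $V=V_\theta^N$ lies in the interior of $\mathcal F$ and $E(V)=E_N$. Let $g$ be the eigenfunction of $H_V$ with eigenvalue $E_N$ given by Lemma 2.2.

Let $W$ be any real trigonometric polynomial with $\|W\|_\infty\le1$. For small $\eta>0$ we have $V+\eta W\in\mathcal F$, with an eigenpair $(\phi',E')$ as above. Then
$$(E'-E_N)(\phi',g)=\eta(W\phi',g),$$
and $|E'-E_N|\le2\eta$ by (5.2). Hence $|(W\phi',g)|\le2|(\phi',g)|$, and so
$$|(W\phi_0,g)|\le2|(\phi_0,g)|+3\epsilon\|g\|.$$
Taking the supremum over $W$ bounds the $L^1$ norms of both the real and the imaginary part of $\phi_0\bar g$. As $N\to\infty$, we have $|g|\to1$ uniformly and $(\phi_0,g)\to0$. We obtain $\|\phi_0\|_{L^1}\le6\epsilon$, contrary to the choice of $\epsilon$.

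By separability, countably many of the open balls $\|\phi-\phi_0\|<\epsilon(\phi_0)$ cover the unit vectors of nonconstant modulus. By Lemma 2.3, an eigenfunction of constant modulus can exist only if $V$ is independent of $x$, and such $V$ form a nowhere dense set. So the potentials for which $H_V$ has an eigenvalue form a meager set.

For any other $V$, the operator $U$ has no eigenvector. If a solution is bounded in some $H^s$, $s>0$, for $t>0$, then $\{U^nu(0)\}_{n\ge0}$ is precompact in $L^2$. A vector with precompact orbit lies in the closed span of the eigenvectors of $U$ [EV]. Hence $u=0$. ∎

*Proof of Theorem 4.* For $s>0$ and $m,A\in\mathbb N$, let $\mathcal O(s,m,A)$ be the set of $V\in C^\infty$ for which
$$\|S(t)u_0\|_{H^s}>A\|u_0\|_{H^m}\quad\text{for some }t>0\text{ and some smooth }u_0.$$
This set is open, because $S(t)u_0$ is continuous in $V$ in $L^2$ and the $H^s$ norm is lower semicontinuous.

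It suffices to prove that it is dense. Indeed, let $V$ lie in all these sets with $1/s,m,A\in\mathbb N$. Then for each such $s$ the maps $S(t):C^\infty(\mathbb T^d)\to H^s$ are not equicontinuous. By the Banach–Steinhaus theorem, a residual set of smooth data has unbounded orbit in all of these spaces.

Let $V_0\neq0$ be a real trigonometric polynomial with $x$-frequencies in $|k|\le K$. Adding a function of $t$ preserves $\mathcal O(s,m,A)$, so we assume $[V_0]=0$. Given $\ell\in\mathbb N$, we find points of $\mathcal O(s,m,A)$ arbitrarily close to $V_0$ in $C^\ell$. Put
$$k_0=(K+1,1,0,\dots,0),\qquad V_\theta=V_0+\theta\cos(k_0\cdot x),\qquad0\le\theta\le\theta_1,$$
with $\theta_1$ small. The vector $k_0$ is primitive, so no frequency of $V_0$ is parallel to it.

Fix an integer $J\ge2$ with $Js>m$, and let $M=2J\ell+2$. Choose $\zeta\in\mathbb Z^d$ with $k\cdot\zeta\ne0$ for $0<|k|\le M|k_0|$. Choose $\nu\in\mathbb Z^d$ orthogonal to $k_0$, with $k\cdot\nu\ne0$ for all those $k$ which are not parallel to $k_0$. For $N$ a large multiple of the numerator of $\omega$, set
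$$\xi=N\zeta,\qquad\xi'=N(0,1,0,\dots,0)+N^J\nu.$$
Lemma 2.1 applies to both vectors, and $k_0\cdot\xi'=N$. By (2.2), as $N\to\infty$,
$$N^2\mu_\xi(\theta)\to\frac14\sum\frac{|k|^2|\hat V_0(k,n)|^2}{(k\cdot\zeta)^2}+\frac{\theta^2|k_0|^2}{8(k_0\cdot\zeta)^2},\qquad N^2\mu_{\xi'}(\theta)\to\frac{\theta^2|k_0|^2}8.$$
At $\theta=0$ the first limit is the larger. After replacing $\zeta$ by a large fixed multiple, it is the smaller at $\theta=\theta_1$. So for large $N$ there is a $\theta$ with $\mu_\xi(\theta)=\mu_{\xi'}(\theta)=:\mu$.

Let $\eta=N^{-2J\ell-1}$. Lemma 2.1 provides
$$f=e^{i(\xi\cdot x-|\xi|^2t-\mu t)}a,\qquad g=e^{i(\xi'\cdot x-|\xi'|^2t-\mu t)}a',$$
which solve (1.1) with potential $V_\theta$ up to errors $O(\eta/N)$, uniformly in $t$. Put
$$W=2\cos\big((\xi'-\xi)\cdot x-(|\xi'|^2-|\xi|^2)t\big).$$
This function has period $T$, and $\|\eta W\|_{C^\ell}=O(1/N)$. In $L^2(\mathbb T^d)$, at each time,
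$$(Wf,g)=1+O(1/N),\qquad(f,g)=O(1/N).$$

Let $u$ solve (1.1) with potential $V_\theta+\eta W$ and $u(0)=f(0)$. Duhamel's formula gives $\|u-f\|\le3\eta t$. Moreover,
$$i\tfrac d{dt}(u,g)=\eta(Wu,g)+O(\eta/N),\qquad|(Wu,g)-1|\le7\eta t+O(1/N).$$
At $t=1/(7\eta)$ we obtain $|(u,g)|\ge\frac17-\frac1{14}-O(1/N)$. Thus $|\hat u(\xi',t)|\ge1/15$, and $\|u(t)\|_{H^s}\ge cN^{Js}$. On the other hand, $\|u(0)\|_{H^m}\le CN^m$. Hence $V_\theta+\eta W\in\mathcal O(s,m,A)$ for large $N$. ∎

*Proof of Theorem 5.* The potential is smooth on $\mathbb T\times[0,2\pi]$. On this set, solve (2.3) and (2.4) with all $\mu_m=0$ and with $[a_m](0)=0$ for $m\ge1$. Write $a_m=\xi^{-m}A_m(x,t)$ and $\Phi=\sum_{m\le4}A_mD^{-m}$. As in (3.1),
$$U\Phi(0)=\Phi(2\pi)+O(D^{-4}).$$
The coefficient $A_1=G/2i$, where $G=\delta\sin(t/2)\sin x$, vanishes at $t=0$ and $t=2\pi$. Hence $U-I=O(D^{-2})$, and
$$U=I+\Phi(2\pi)-\Phi(0)+O(D^{-4}).$$

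At both endpoints, $A_2-[A_2]=\frac i4\partial_x^{-1}G_t$. This equals $-\frac{i\delta}8\cos x$ at $t=0$ and $\frac{i\delta}8\cos x$ at $t=2\pi$. By (2.4) and the computation in (2.5),
$$[A_2](2\pi)=-\frac i4\int_0^{2\pi}[V^2]\,dt=-\frac{i\pi\delta^2}8.$$
Therefore, with a smooth function $w_1$,
$$U=I-iw(x)D^{-2}+w_1(x)D^{-3}+O(D^{-4}),\qquad w=\tfrac\delta8(\pi\delta-2\cos x).\tag{5.3}$$
If $\delta>2/\pi$, then $w>0$, and Lemma 3.2 gives (1.2).

Let $\delta\le2/\pi$, and let $\varphi_\tau$ be the Hamiltonian flow of $p=w(x)\xi^{-2}$ on $\{\xi>0\}$. On the level set $p=1$ we have $\xi=\sqrt{w(x)}$ and $\dot x=-2/\xi$. Since $w$ has a zero, there are points $z_0=(x_0,\xi_0)$ on this level set, with $\xi_0$ arbitrarily small, such that
$$\varphi_{\tau_*}(z_0)=z_1=(\pi,\xi_1),\qquad\xi_1=\sqrt{w(\pi)},$$
for some $\tau_*>0$.

Fix such a $z_0$. Take a smooth $0\le\chi\le1$, supported in a small neighbourhood of $z_1$ inside $\{\xi>\xi_1/2\}$, with $\chi(z_1)=1$. The functions $\chi_\tau=\chi\circ\varphi_\tau$, $0\le\tau\le\tau_*$, are supported in a fixed compact subset of $\{\xi>0\}$.

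Define $\operatorname{Op}_h(\chi)e^{ijx}=\chi(x,hj)e^{ijx}$. We use two standard facts on compactly supported symbols [Z]. In operator norm on $L^2$,
$$[\operatorname{Op}_hq,\operatorname{Op}_h\chi]=\tfrac hi\operatorname{Op}_h\{q,\chi\}+O(h^2),\qquad\|\operatorname{Op}_h\chi\|\le\sup|\chi|+o(1).$$
On the relevant frequencies, $D^{-1}$ has size $O(h)$. Thus (5.3) gives
$$U^{-1}\operatorname{Op}_h(\chi_\tau)U=\operatorname{Op}_h(\chi_\tau+h^3\{p,\chi_\tau\})+O(h^4)=\operatorname{Op}_h(\chi_{\tau+h^3})+O(h^4).$$
Take $h^3=\tau_*/n$ and iterate $n$ times:
$$U^{-n}\operatorname{Op}_h(\chi)U^n=\operatorname{Op}_h(\chi_{\tau_*})+O(h).$$

Let $v_h$ be a normalized coherent state at $z_0$. Then $\|v_h\|_{H^s}\sim(\xi_0/h)^s$, and $\|\operatorname{Op}_h(\chi)U^nv_h\|\to1$. The latter forces $\|U^nv_h\|_{H^s}\ge(1-o(1))(\xi_1/2h)^s$. Hence
$$\sup_n\|U^n\|_{H^s\to H^s}\ge(\xi_1/2\xi_0)^s.$$
Letting $\xi_0\to0$ shows that (1.2) fails. ∎
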